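\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\F}{\mathcal{F}}

\title{All two-colorable tournaments satisfy
$\epsilon(H)=\Omega\bigl(\frac{1}{|H|^{2}\log^{3}|H|}\bigr)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every tournament $H$ whose vertex set is the union of two transitive sets has Erd\H{o}s--Hajnal coefficient $\epsilon(H)\ge c/(|H|^{2}\log^{3}|H|)$, where $c>0$ is absolute. For prime galaxies this improves Choromanski's bound $c/(|H|^{5}\log|H|)$. For two-colorable tournaments in general it is the first polynomial bound. For galaxies in which only boundedly many stars interleave, including all tournaments whose backward edges form a matching, we obtain $\epsilon(H)=\Omega(1/(|H|\log^{2}|H|))$. This is optimal up to logarithmic factors when $H$ is prime. Our method also shows that every $n$-vertex graph of VC-dimension at most $d$ has a clique or an independent set of size at least $n^{1/(250d)}$. The best previous exponent was $(Cd)^{-d}$, and the order $1/d$ is best possible.
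\end{abstract}

\noindent{\bf Keywords:} the Erd\H{o}s--Hajnal Conjecture, transitive subtournaments, galaxies, two-colorable tournaments, VC-dimension

\section{Introduction}

This paper concerns the \emph{EH coefficient} $\epsilon(H)$, the exponent that measures how large a transitive subtournament is forced by forbidding a tournament $H$. The Erd\H{o}s--Hajnal Conjecture says that it is always positive. Even where this is known, there is a wide gap in our knowledge of its size. For prime $H$ it is $O(\log|H|/|H|)$, while most proofs of positivity give bounds that are exponentially small in $|H|$, or worse. The main exception is the bound $\Omega(1/(|H|^{5}\log|H|))$ of Choromanski \cite{chor} for prime galaxies.

We lower the exponent $5$ to $2$, and we do so for the much larger class of two-colorable tournaments. For prime galaxies of bounded width we show that the true exponent is $1$. The main new tool is a weighted count of shattered sets, used as a potential while a tournament is cut into more and more nearly ordered pieces. The same potential determines the order of the Erd\H{o}s--Hajnal exponent for graphs of bounded VC-dimension.

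\subsection{Notation}

Logarithms are binary. Throughout, $H$ is a tournament with $h=|H|\ge3$ vertices, and constants hidden in $O(\cdot)$ are absolute. We write $x\to y$ if $(x,y)$ is an edge. A vertex set is \emph{transitive} if it spans no directed cycle, and $\tr(T)$ is the largest size of a transitive set in $T$. Recall that $\tr(T)>\log|T|$. A tournament is \emph{two-colorable} if its vertex set is the union of two transitive sets, and \emph{$H$-free} if it has no subtournament isomorphic to $H$.

A family $\F$ of sets \emph{shatters} a set $S$ if every subset of $S$ equals $F\cap S$ for some $F\in\F$. The \emph{VC-dimension} of a graph is the largest size of a set shattered by the family of its vertex neighborhoods. In a tournament, we say that a vertex set $X$ \emph{shatters} $S$ if $X\cap S=\emptyset$ and the out-neighborhoods of the vertices of $X$ shatter $S$. We write $F+z$ and $F-z$ for $F\cup\{z\}$ and $F\setminus\{z\}$.

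\subsection{The Conjecture and prime tournaments}

Let $\epsilon(H)$ be the supremum of the numbers $\epsilon$ such that $\tr(T)\ge|T|^{\epsilon}$ for all nonempty $H$-free tournaments $T$. Alon, Pach and Solymosi \cite{aps} showed that the conjecture of Erd\H{o}s and Hajnal \cite{eh} is equivalent to the following.

\begin{conjecture}
Every tournament $H$ satisfies $\epsilon(H)>0$.
\end{conjecture}

They also reduced it to \emph{prime} tournaments. These are the tournaments in which every set $S$ with $1<|S|<h$ contains both an in-neighbor and an out-neighbor of some vertex outside $S$. Every prime $H$ satisfies
\begin{equation}\label{upper}
\epsilon(H)=O\Bigl(\frac{\log h}{h}\Bigr);
\end{equation}
see \cite[Appendix A]{chor}. Choromanski \cite{chor} conjectured that $\epsilon(H)=\Omega(1/h)$.

\section{Main results and related work}

Our main result is the following.

\begin{theorem}\label{main}
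There exists $c>0$ such that every two-colorable tournament $H$ satisfies
\[
\epsilon(H)\ge\frac{c}{h^{2}\log^{3}h}.
\]
\end{theorem}

Primality is not assumed. The theorem applies whenever the backward edges in some ordering of $H$ form a forest, and so to all galaxies and constellations. It also applies to all tournaments on at most six vertices, since these are two-colorable \cite{nl}.

For galaxies we can say more. The \emph{width} of a galaxy, defined in Section~3, measures how many of its stars have interleaved leaves. It is always at most $h/2$. It equals $1$ if the backward edges form a matching or a single star.

\begin{theorem}\label{galaxy}
There exists $c>0$ such that every galaxy $H$ of width $u$ satisfies
\[
\epsilon(H)\ge\frac{c}{u\,h\log^{2}h}.
\]
\end{theorem}

Together with \eqref{upper}, these two theorems immediately give:

\begin{theorem}\label{tight}
Prime two-colorable tournaments satisfy
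\[
-2-o(1)\le\frac{\log\epsilon(H)}{\log h}\le-1+o(1).
\]
Prime galaxies of width $h^{o(1)}$ satisfy $\epsilon(H)=h^{-1+o(1)}$.
\end{theorem}

We do not reach the conjectured bound $\Omega(1/h)$. We also leave open whether $\epsilon(H)\ge h^{-1-o(1)}$ for all two-colorable tournaments, or even for all galaxies. However, when the parameter is the VC-dimension, our method gives the exact order.

\begin{theorem}\label{vc}
Let $d\ge1$. Every $n$-vertex graph of VC-dimension at most $d$ has a clique or an independent set of size at least $n^{1/(250d)}$. The exponent cannot be replaced by any number greater than $8/d$.
\end{theorem}

We now compare these results with earlier ones. Berger, Choromanski and Chudnovsky \cite{bcc} proved the Conjecture for galaxies. To our knowledge, the bound $\Omega(1/(h^{5}\log h))$ of \cite{chor} has remained the best for prime galaxies. That paper also obtained $\epsilon(H)=h^{-1+o(1)}$ for prime stars. For constellations, Choromanski and Jebara \cite{cj} gave a doubly exponentially small bound.

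Fox, Pach and Suk \cite{fps} found cliques or independent sets of size $2^{(\log n)^{1-o(1)}}$ in graphs of bounded VC-dimension, by repeatedly grouping vertices with similar neighborhoods. Nguyen, Scott and Seymour \cite{nss6} obtained a power of $n$, with exponent $2^{-2^{O(d)}}$, and deduced the Conjecture for two-colorable tournaments. Sun, Wang and Zeng \cite{swz} recently improved the exponent to $(Cd)^{-d}$. The bounds on $\epsilon(H)$ that follow from these results are at best exponentially small in $h$. The Conjecture is also known for the buildable tournaments of \cite{nss4}; Theorem~\ref{main} covers those that are two-colorable.

Like \cite{fps}, we group vertices by their neighborhoods. We estimate the resulting errors with the resampling argument from Haussler's packing theorem \cite{haussler}. We do not use the iterative sparsification of \cite{nss6,swz}. The proof of Theorem~\ref{galaxy} is separate. It sharpens the strategy of \cite{bcc,chor}, in which leaves are embedded in large transitive sets of a minimal counterexample.

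The remaining sections are arranged as follows:
\begin{itemize}
\item Section 3 defines galaxies and their width,
\item Section 4 collects the tools,
\item Sections 5, 6 and 7 prove Theorems \ref{main}, \ref{galaxy} and \ref{vc}, respectively.
\end{itemize}

\section{Galaxies and their width}

Given an ordering of $V(H)$, an edge is \emph{backward} if it is directed from a later vertex to an earlier one. We call the ordering a \emph{galaxy ordering} if each component of the undirected graph of backward edges is a single vertex or a star, and no center of a star lies between two leaves of any one star, its own included. In a star with one edge, either end may be designated the center. A \emph{galaxy} is a tournament with a galaxy ordering. Its centers form a transitive set, and so do its other vertices.

A \emph{cutting} of a galaxy ordering is a partition into intervals such that every center is an interval by itself and the leaves of each star lie in a single interval. The centers together with the maximal runs of non-centers always form a cutting. The \emph{width} of a galaxy is the least $u\ge1$ such that, in some cutting of some galaxy ordering, each interval contains the leaves of at most $u$ stars.

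\section{Tools}

A \emph{blockade} in a tournament is a sequence $(B_1,\dots,B_m)$ of disjoint nonempty vertex sets, called \emph{blocks}. Its \emph{backward graph} $G$ joins $x\in B_i$ to $y\in B_j$ when $i<j$ and $y\to x$. When a blockade is given, the word \emph{neighbor} and the notation $N(x)$ refer to $G$.

A vertex $x\in B_i$ has \emph{weight} $w(x)=1/|B_i|$, and vertices outside the blockade have weight $0$. Put
\[
w(S)=\sum_{x\in S}w(x),\qquad \pi(S)=\prod_{x\in S}w(x).
\]
The \emph{degree} of $x$ is $w(N(x))$. The \emph{defect} of the blockade is $\sum_{xy\in E(G)}w(x)w(y)$, that is, the sum over all pairs of blocks of the density of backward edges. A set of vertices of the blockade is \emph{rainbow} if it meets each block at most once. For any set $Y$ and integer $r\ge0$ we have
\begin{equation}\label{small}
\sum_{S\subseteq Y,\ |S|\le r}\pi(S)\le\sum_{j=0}^{r}\frac{w(Y)^j}{j!}\le(1+w(Y))^{r}.
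\end{equation}

\begin{lemma}\label{replace}
Suppose that every subset of $X$ with more than $|X|/2$ vertices contains a blockade with $r$ blocks of equal size that has a given property. Then there is a random blockade of this kind in $X$ in which every vertex has expected weight at most $2r/|X|$.
\end{lemma}

\begin{proof}
Remove disjoint blockades of this kind until they cover $M\ge|X|/2$ vertices. Choose one with probability proportional to its number of vertices. Each covered vertex has expected weight $r/M$.
\end{proof}

If we apply Lemma~\ref{replace} independently in each block of a blockade and concatenate the results, then the new weights satisfy
\begin{equation}\label{marginal}
\E\,\pi'(S)\le(2r)^{|S|}\pi(S)
\end{equation}
for every rainbow set $S$ of the old blockade.

The next lemma is standard. It goes back to \cite{eh}; see \cite{fs,chor} for quantitative versions. We prove the form that we need.

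\begin{lemma}\label{sparse}
There is an absolute constant $C_0$ such that the following holds for every integer $N\ge h$, with $\delta(N)=2^{-C_0h\log^{2}N}$. Every $H$-free tournament on $n\ge1/\delta(N)$ vertices has a blockade of defect at most $1/N$ with $N$ blocks of equal size, this size being at least $\delta(N)n$.
\end{lemma}

\begin{proof}
Put $\lambda=1/(16N^{5})$. We first show that any set $X$ of at least $h$ vertices contains a blockade of defect at most $\lambda$ with two equal blocks of size at least $\lambda^{h}|X|/(2h^{2})$.

Give the vertices of $H$ disjoint candidate sets of size $\lfloor|X|/h\rfloor$ in $X$. Try to embed them one at a time, always choosing a candidate that is correctly joined to at least a $\lambda$ fraction of each later candidate set, and shrinking those sets accordingly. This must fail at some step. Then at least a $1/h$ fraction of the current candidates fail because of the same later set. This gives two sets of the required size with density at most $\lambda$ in one direction. By averaging, we may make their sizes equal without increasing this density.

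Now start with one block containing all vertices, and perform $j=\lceil\log N\rceil$ rounds of Lemma~\ref{replace} with $r=2$. Each round multiplies block sizes by at least $\lambda^{h}/(4h^{2})$. For large $C_0$ we have $(\lambda^{h}/(4h^{2}))^{j}\ge\delta(N)$, so every block to be split has at least $2h$ vertices. By \eqref{marginal}, the expected defect $W_i$ after $i$ rounds satisfies $W_{i+1}\le16W_i+2^{i}\lambda$. Thus $W_j\le16^{j}\lambda\le1/N$. Keep $N$ blocks and pass to independent uniformly random subsets of a common size. This does not increase the expected defect.
\end{proof}

We use two known facts about set systems. The first is due to Pajor \cite{pajor}, and the second to Haussler, Littlestone and Warmuth \cite{hlw}.

\begin{lemma}\label{known}
Let $\F$ be a family of subsets of a finite set.
\begin{enumerate}
\item[(a)] $\F$ shatters at least $|\F|$ sets.
\item[(b)] If $\F$ shatters no set of size greater than $k$, then at most $k|\F|$ unordered pairs of members of $\F$ differ in exactly one element.
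\end{enumerate}
\end{lemma}

As in \cite{haussler}, we apply (b) in a weighted form. Terms $0/0$ are read as $0$.

\begin{lemma}\label{weighted}
Let $P$ be a probability distribution on a finite family of sets, and let $\mathcal{E}$ be a collection of pairs of sets. Suppose that every subfamily $\F$ of the support of $P$ contains at most $k|\F|$ pairs from $\mathcal{E}$. Then
\[
\sum_{\{F,F'\}\in\mathcal{E}}\frac{P(F)P(F')}{P(F)+P(F')}\le k.
\]
\end{lemma}

\begin{proof}
Each term is at most $\min(P(F),P(F'))$. Apply the hypothesis to $\F_s=\{F:P(F)>s\}$ and integrate over $s\ge0$, using $\int_0^\infty|\F_s|\,ds=1$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $H$ be two-colorable and let $T$ be an $H$-free tournament on $n$ vertices. We first show that shattered transitive sets in $T$ have size at most $k=O(h^{2}\log^{2}h)$. We then deduce that $\tr(T)\ge n^{\Omega(1/(k\log k))}$.

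\subsection{Shattered transitive sets are small}

\begin{lemma}\label{cube}
Put $\Delta=\log(1/\delta(4h^{4}))$ and $k=\lceil1000h(\Delta+h)\rceil$. No set of vertices of $T$ shatters a transitive set of size $k$.
\end{lemma}

\begin{proof}
Partition $V(H)$ into transitive sets $\{p_1,\dots,p_a\}$ and $\{q_1,\dots,q_b\}$, each listed so that its edges point forward. Suppose that the transitive set $\{z_1,\dots,z_k\}$, listed in the same way, is shattered. Choose one vertex outside it for each of its subsets. Identify these vertices with the strings in $\{0,1\}^{k}$, where the $c$th bit of $x$ is $1$ exactly when $x\to z_c$.

By Lemma~\ref{sparse} there is a blockade $(A_1,\dots,A_a)$ in $\{0,1\}^k$ with $|A_i|\ge2^{k-\Delta}$ and defect at most $1/(4h^{4})$. We will choose strings $x_i\in A_i$ that contain the pattern of $H$, while keeping each pair of them close to uniform.

Generate the strings together, one coordinate at a time. At the current coordinate, let $\alpha_i$ be the fraction having next bit $1$ among the strings of $A_i$ that extend the current prefix of $x_i$. Call the coordinate \emph{balanced} if $\alpha_i\in[1/3,2/3]$ for all $i$. At each balanced coordinate, toss an independent coin with heads probability $\rho=8h/k$. At the $r$th head, for $r\le b$, we \emph{plant} $q_r$: for every $i$, the bit of $x_i$ is set to $1$ if $p_i\to q_r$ and to $0$ otherwise. In all other cases the bits are independent, that of $x_i$ being $1$ with probability $\alpha_i$. The resulting string $x_i$ always belongs to $A_i$.

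\medskip\noindent\emph{All of $q_1,\dots,q_b$ are planted with probability at least $1/2$.}
Fix $i$. Let $M_c$ be the number of strings in $A_i$ that agree with $x_i$ in the first $c$ coordinates, and put $D_c=k-c-\log M_c$. Then $D_0\le\Delta$ and $D_k=0$. A planting increases $D_c$ by at most $\log3-1<1$. Any other step has expected increment $\mathrm{H}_2(\alpha_i)-1$, where $\mathrm{H}_2$ is the binary entropy. This is never positive, and it is at most $-1/13$ if $\alpha_i\notin[1/3,2/3]$. So the latter happens at most $13(\Delta+h)$ times in expectation.

Summing over $i$, the expected number of unbalanced coordinates is at most $k/8$. Hence at least $k/2$ coordinates are balanced with probability at least $3/4$. The number of heads in $\lceil k/2\rceil$ tosses has mean at least $4h$. By Chebyshev's inequality it is less than $h$ with probability at most $4/(9h)<1/4$. This proves the assertion.

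\medskip\noindent\emph{With probability greater than $1/2$, we have $x_i\to x_j$ for all $i<j$.}
Fix $i<j$. Let $\nu$ be the law of $(x_i,x_j)$ and let $\mu$ be the uniform law on $A_i\times A_j$. Condition on the two prefixes, and let $\beta$ be the law of the next two bits under $\mu$. Under $\nu$ their law is $(1-\theta)\beta+\theta\beta'$ for some law $\beta'$, where $\theta\le\rho$ is the conditional probability of a planting. Moreover $\theta=0$ unless all four values of $\beta$ are at least $1/9$. Summing over the support of $\beta$, we get
\[
\sum\frac{((1-\theta)\beta+\theta\beta')^{2}}{\beta}
=1+\theta^{2}\Bigl(\sum\frac{\beta'^{2}}{\beta}-1\Bigr)\le1+8\rho^{2}.
\]
Applying this at each coordinate gives
$\E_\mu(\nu/\mu)^{2}\le(1+8\rho^{2})^{k}\le e^{512h^{2}/k}<2$.
The event $x_j\to x_i$ has $\mu$-probability at most $1/(4h^{4})$. By the Cauchy--Schwarz inequality, its $\nu$-probability is less than $1/h^{2}$. There are fewer than $h^{2}/2$ pairs, so the assertion follows.

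\medskip
Some outcome satisfies both assertions. In it, $x_1,\dots,x_a$ and the vertices $z_c$ at the planted coordinates form a copy of $H$, a contradiction.
\end{proof}

\subsection{Doubling the number of blocks}

From now on $k$ is as in Lemma~\ref{cube}. A \emph{chain} of a blockade is a rainbow set containing no edge of the backward graph. Chains are transitive, so shattered chains have at most $k$ vertices. The \emph{potential} of a block $B$ is
\[
\Phi(B)=\sum_{S}\pi(S),
\]
summed over the chains $S$ shattered by $B$. The empty chain contributes $1$.

Call a blockade \emph{$(m,\eta,\sigma)$-good} if it has at least $m$ blocks, all degrees are at most $\eta$, and every block $B$ satisfies $|B|\ge\sigma\Phi(B)$. In particular, its blocks have size at least $\sigma$. We will double $m$ while preserving $\eta$ and dividing $\sigma$ by a factor that does not depend on $m$. A block may shrink a great deal in one step, but then its potential shrinks as well.

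\begin{lemma}\label{trim}
Suppose that for a random, possibly empty, blockade,
\[
\E(\text{number of blocks})\ge m,\qquad
\E(\text{defect})\le\eta m,\qquad
\E\sum_B\frac{\Phi(B)}{|B|}\le\frac m\sigma,
\]
where $m,\eta,\sigma>0$. Then there is an $(m/2,\,32\eta,\,\sigma/2^{k+3})$-good blockade.
\end{lemma}

\begin{proof}
Call a block \emph{bad} if its average degree exceeds $8\eta$ or if $\Phi(B)/|B|>4/\sigma$. The average degrees of the blocks sum to twice the defect, so the expected number of bad blocks is at most $m/2$. Fix an outcome in which at least $m/2$ blocks are not bad. Delete the bad blocks, and the vertices of degree greater than $16\eta$. Each remaining block keeps at least half of its vertices. So weights at most double, degrees are at most $32\eta$, and potentials grow by a factor of at most $2^{k}$.
\end{proof}

The next lemma adds blocks at the price of larger degrees.

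\begin{lemma}\label{split}
Let $N\ge h$ be an integer and put $\Lambda_1=16(12kN^{2})^{k}/\delta(N)$. If there is an $(m,\eta,\sigma)$-good blockade with $\sigma\ge\Lambda_1$, then there is an $(mN/2,\,32(1+2N\eta),\,\sigma/\Lambda_1)$-good blockade.
\end{lemma}

\begin{proof}
We may assume that the blockade is $(B_1,\dots,B_m)$. Its blocks have size at least $2/\delta(N)$. By Lemmas \ref{replace} and \ref{sparse}, we can replace each $B_i$, independently, by a random blockade of defect at most $1/N$ with $N$ blocks of size at least $\delta(N)|B_i|/2$. The old defect is at most $\eta m/2$. By \eqref{marginal}, the expected new defect is at most
\[
m/N+(2N)^{2}\eta m/2\le(1+2N\eta)mN.
\]

Let $C\subseteq B_i$ be a new block and let $S$ be a new chain shattered by $C$. Form $S_0$ by keeping the first vertex of $S$ in each $B_j$, $j\ne i$, that $S$ meets. Then $S_0$ is an old chain shattered by $B_i$. The set $S\setminus S_0$ has at most $k$ vertices, and it lies in a union of at most $(k+1)N$ new blocks determined by $S_0$. By \eqref{small}, the new potential satisfies
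\[
\Phi'(C)\le(3kN)^{k}\sum_{S_0}\pi'(S_0),
\]
where $S_0$ ranges over the old chains shattered by $B_i$. By \eqref{marginal}, the right side has expectation at most $(6kN^{2})^{k}\Phi(B_i)$. Hence
\[
\E\sum_C\frac{\Phi'(C)}{|C|}\le mN\cdot\frac{2(6kN^{2})^{k}}{\delta(N)\sigma}.
\]
Now apply Lemma~\ref{trim}.
\end{proof}

The following lemma is the key step. Keeping a random $p$ fraction of the blocks would reduce the degree bound from $D$ to about $pD$. We reduce it to $O(pk)$.

\begin{lemma}\label{clean}
Let $D\ge k$ be an integer, and put $p=1/(8D^{2})$ and $\Lambda_2=2^{k+4}(1+kD)^{5D}$. If there is an $(m,D,\sigma)$-good blockade, then there is a $(pm/4,\,128pk,\,\sigma/\Lambda_2)$-good blockade.
\end{lemma}

\begin{proof}
We may assume that the blockade is $(B_1,\dots,B_m)$. The symbols $G,N(\cdot),w,\pi,\Phi$ refer to it. Choose $x_i\in B_i$ uniformly, and put each index $i$ in a set $J$ with probability $p$, all independently. Let $L=\{x_j:j\notin J\}$. For $i\in J$ define
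\[
F_i=N(x_i)\cap L,\qquad C_i=\{x\in B_i:N(x)\cap L=F_i\}.
\]
We \emph{keep} an index $i\in J$ if $|F_i|\le4D$ and, for every other $j\in J$, we have $x_j\notin N(x_i)$ and $F_i\cap F_j=\emptyset$. The new blockade consists of the sets $C_i$ with $i$ kept. We verify the three hypotheses of Lemma~\ref{trim}.

\medskip\noindent\emph{The number of blocks.}
Condition on $i\in J$ and on $x_i$. Since all degrees are at most $D$, the three requirements for keeping $i$ fail with probabilities at most $1/4$, $pD$ and $pD^{2}$. These sum to at most $1/2$. So the expected number of new blocks is at least $m'=pm/2$.

\medskip\noindent\emph{The defect.}
For $i\in J$ choose $x_i'\in C_i$ uniformly and independently. For $i\ne j$ let
\[
a_{ij}=\Pr\bigl[\,i,j\in J,\ F_i\cap F_j=\emptyset,\ x_j\in N(x_i')\setminus N(x_i)\,\bigr].
\]
Suppose that $i$ and $j$ are kept and $x_i'x_j'\in E(G)$. Since $x_ix_j\notin E(G)$, either $x_j\in N(x_i')\setminus N(x_i)$ or $x_i'\in N(x_j')\setminus N(x_j)$. Interchanging $x_i$ and $x_i'$ does not change the joint law or the set $F_i$. Therefore the pair $\{i,j\}$ contributes at most $a_{ij}+a_{ji}$ to the expected defect.

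Fix $i$. For a rainbow set $Z$ disjoint from $B_i$, let $P_Z(F)$ be the fraction of vertices $x\in B_i$ with $N(x)\cap Z=F$. For $z\in Z$ put
\[
f(Z,z)=\sum_{\substack{F\subseteq Z-z\\ F\cap N(z)=\emptyset}}
\frac{P_Z(F)\,P_Z(F+z)}{P_Z(F)+P_Z(F+z)}.
\]
We claim that
\begin{equation}\label{oneinc}
\sum_{z\in Z}f(Z,z)\le k.
\end{equation}
Define the \emph{core} of $F$ to be the set of vertices of $F$ that have a neighbor in $F$. In each term above, $F$ and $F+z$ have the same core. Consider any family of sets in the support of $P_Z$ with a common core. A set shattered by this family avoids the core and is contained in some member, so it is a chain. It is also shattered by $B_i$, because for each fixed $z$, adjacency in $G$ between $z$ and $x\in B_i$ encodes the direction of their edge. It therefore has at most $k$ vertices. Applying Lemma~\ref{known}(b) separately for each core verifies the hypothesis of Lemma~\ref{weighted}, and \eqref{oneinc} follows.

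Given $i,j\in J$, and given $L$ and $x_j$, the event defining $a_{ij}$ has probability $f(L+x_j,x_j)$. The law of $(L+x_j,x_j)$ given $i,j\in J$ equals the law of $(L,x_j)$ given $i\in J$ and $j\notin J$. Consequently
\[
\sum_{j\ne i}a_{ij}
=\frac{p^{2}}{1-p}\,\E\Bigl[\sum_{z\in L}f(L,z)\Bigm| i\in J\Bigr]\le2p^{2}k.
\]
So the expected defect is at most $2p^{2}km=4pk\,m'$.

\medskip\noindent\emph{The potential.}
Fix $J$ and $L$, and let $i\in J$. Partition each $B_j$, $j\in J$, into \emph{cells} according to the \emph{trace} $N(x)\cap L$. The sets $C_j$ are independent random cells, each chosen with probability proportional to its size. In particular, $\E[\mathbf{1}_{z\in C_j}/|C_j|]=w(z)$ for $z\in B_j$. Writing $\Phi'$ for the new potential, we get
\[
\E\Bigl[\mathbf{1}_{i\text{ kept}}\frac{\Phi'(C_i)}{|C_i|}\Bigm|J,L\Bigr]
\le\frac1{|B_i|}\sum_S\pi(S)\,n_L(S).
\]
Here $S$ ranges over the chains in $\bigcup_{j\in J-i}B_j$, and $n_L(S)$ counts the cells of $B_i$ that shatter $S$ and have a trace of size at most $4D$.

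By Lemma~\ref{known}(a), the traces of these cells shatter at least $n_L(S)$ sets $R\subseteq L$. Each such $R$ has at most $4D$ vertices, and $B_i$ shatters $R\cup S$. Given $J$, a fixed rainbow set $R\subseteq\bigcup_{j\notin J}B_j$ lies in $L$ with probability $\pi(R)$, and $R\cup S$ determines both $R$ and $S$. Averaging over $L$ therefore bounds the right side by $|B_i|^{-1}\sum_W\pi(W)$, where $W$ ranges over the rainbow sets of size at most $5D$ shattered by $B_i$.

In each such $W$ choose a maximal chain $U$. It is shattered by $B_i$, so $|U|\le k$. Every vertex of $W\setminus U$ has a neighbor in $U$, and the vertices with a neighbor in $U$ have total weight at most $kD$. By \eqref{small},
\[
\sum_W\pi(W)\le(1+kD)^{5D}\,\Phi(B_i).
\]
Since $\Pr[i\in J]=p$, summing over $i$ gives
\[
\E\sum_{i\text{ kept}}\frac{\Phi'(C_i)}{|C_i|}\le m'\cdot\frac{2(1+kD)^{5D}}{\sigma}.
\]
Lemma~\ref{trim} completes the proof.
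\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $D=2^{18}k$, $p=1/(8D^{2})$, $N=16/p$ and $\Lambda=\Lambda_1\Lambda_2$. Since $k\ge h^{2}$, we have
\[
D+1\le\log\Lambda=O(k\log k)=O(h^{2}\log^{3}h).
\]
Given an $(m,D,\sigma)$-good blockade with $\sigma\ge\Lambda$, apply Lemma~\ref{clean} and then Lemma~\ref{split}. The result has at least $(pm/4)(N/2)=2m$ blocks and degrees at most $32(1+4096k)\le D$. So it is $(2m,D,\sigma/\Lambda)$-good.

The blockade $(V(T))$ is $(1,D,n)$-good. After $t=\lfloor\log n/\log\Lambda\rfloor$ rounds we have a blockade with $m\ge2^{t}$ blocks and degrees at most $D$. A random choice of one vertex from each block spans at most $mD/2$ backward edges in expectation. By Tur\'an's theorem there is a chain of size at least $m/(D+1)$. With $\epsilon=1/(2\log\Lambda)$, this gives
\[
\tr(T)\ge\frac{n^{2\epsilon}}{2D+2}.
\]
If $n^{\epsilon}\ge2D+2$, then $\tr(T)\ge n^{\epsilon}$. If $n^{\epsilon}\le2$, then $\tr(T)\ge\min(n,2)\ge n^{\epsilon}$. In the remaining case,
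\[
\tr(T)>\log n>1/\epsilon\ge2D+2>n^{\epsilon}.
\]
Thus $\epsilon(H)\ge1/(2\log\Lambda)$, as required.
\end{proof}

\section{Proof of Theorem \ref{galaxy}}

\begin{proof}
Fix a galaxy ordering and a cutting that witness the width $u$. Put
\[
N=2^{10}h^{4},\qquad \delta=\delta(N),\qquad
s=\log(2/\delta)+4h\log(4h),\qquad \epsilon=\frac1{32su}.
\]
Then $s=O(h\log^{2}h)$. Suppose that $T$ is a smallest $H$-free tournament with $\tr(T)<n^{\epsilon}$, where $n=|T|$. Then $n^{\epsilon}>2$, so $n^{\epsilon}>\tr(T)>\log n>32s$.

By minimality, every proper subset $X$ of $V(T)$ with $|X|\ge2^{-s}n$ contains a transitive set of size at least $2^{-s\epsilon}n^{\epsilon}\ge(1-s\epsilon)n^{\epsilon}$. Hence, if $R$ is a transitive set disjoint from such an $X$, and all edges between $R$ and $X$ have the same direction, then
\begin{equation}\label{critical}
|R|<s\epsilon n^{\epsilon}.
\end{equation}

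By Lemma~\ref{sparse} there is a blockade of defect at most $1/N$ with one block of size at least $\delta n$ for each interval of the cutting, in the same order. We shrink its blocks in two rounds.

\medskip\noindent\emph{Blocks for non-centers.}
Let $\ell=\lceil n^{\epsilon}/(8h)\rceil$, so that $4h\ell\le\frac34n^{\epsilon}\le(1-s\epsilon)n^{\epsilon}$. Using Lemma~\ref{replace} with $r=1$, independently replace the block of each interval of non-centers by a random transitive set of size $4h\ell$. Divide this set, in its transitive order, into $4h$ consecutive \emph{segments} of size $\ell$.

\medskip\noindent\emph{Blocks for centers.}
Let $A$ be the block of a center, and let $L$ be the transitive set chosen for the interval containing its leaves. Start with any $X\subseteq A$ with $|X|>|A|/2$, and repeat the following step while it is possible. Find an unmarked segment $J$ of $L$ and a set $J'\subseteq J$ with $|J'|\ge\ell/2$, such that at least $|X|/(4h)$ vertices of $X$ have no neighbor in $J'$. Mark $J$, and replace $X$ by the set of these vertices.

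There are at most $4h$ steps, so at the end $|X|\ge2^{-s}n$. The union of the sets $J'$ is transitive and has no backward edges to or from $X$. By \eqref{critical}, the number of marked segments is at most $2s\epsilon n^{\epsilon}/\ell\le h/u$. Using Lemma~\ref{replace} again, replace $A$ by a random set $X$ obtained in this way, together with its marks. Do this independently for the different centers, given the first round.

\medskip\noindent\emph{The embedding.}
Each vertex has its weight at most doubled in expectation, in just one of the two rounds. So the expected defect is at most $4/N$. Fix an outcome with at most this defect.

We assign a set $Y_v$ to each $v\in V(H)$. For a center, $Y_v$ is its block. In the transitive set of an interval of non-centers, at most $u\cdot h/u=h$ segments are marked by some center. Assign distinct unmarked segments to the vertices of this interval, in order.

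The density of backward edges between any two sets $Y_v,Y_{v'}$ is at most $(4h)^{2}\cdot4/N=1/(16h^{2})$. Call $y\in Y_v$ \emph{heavy} if it has more than $|Y_{v'}|/(4h)$ neighbors in some $Y_{v'}$. By Markov's inequality, at most a quarter of each $Y_v$ is heavy.

We embed the stars and single vertices of the galaxy one at a time, with $v$ going into $Y_v$. A vertex is \emph{available} if it is not heavy and has no neighbor among the vertices used for earlier components. We use only available vertices, so at least half of each unused $Y_v$ is always available. For a single vertex, take any available vertex.

For a star with center $v$, the segment of each leaf is unmarked. So fewer than $|Y_v|/(4h)$ vertices of $Y_v$ lack an available neighbor in that segment. Some available vertex of $Y_v$ therefore has an available neighbor in the segment of every leaf. Use this vertex and these neighbors.

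Within an interval, all edges between chosen vertices point forward. Between different intervals, the backward edges are exactly those joining a center to its own leaves. We have found a copy of $H$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{vc}}

Let $G$ be a graph of VC-dimension at most $d$ on a set $V$ of $n$ vertices. In this section $N(x)$ is the neighborhood in $G$, and a set $B\subseteq V$ \emph{shatters} $S$ if $\{N(x):x\in B\}$ does. All shattered sets are now small, and this permits a simpler process. For a nonempty set $B\subseteq V$ and a finite measure $\nu$ on $V$, put
\[
\Phi(B,\nu)=\sum_{S\text{ shattered by }B}\ \prod_{z\in S}\nu(z)\ \ge1.
\]
Shattered sets have size at most $d$, and their subsets are shattered. Hence
\begin{equation}\label{growth}
\Phi(B,3\nu)\le3^{d}\,\Phi(B,\nu),\qquad
\Phi(B,\nu+\nu')\le e^{\nu'(V)}\,\Phi(B,\nu).
\end{equation}

To \emph{refine $B$ by $\nu$}, form a random set $L$ containing each $z\in V$ independently with probability $\nu(z)/(1+\nu(z))$. Partition $B$ into cells according to the trace $N(x)\cap L$. Choose $x\in B$ uniformly, and output $x$ together with its cell $C$.

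\begin{lemma}\label{refine}
Let $(x,C)$ be obtained by refining $B$ by $\nu$, and let $x'$ be a further uniform vertex of $C$. Then $x'$ is uniformly distributed on $B$, and
\[
\E\,\nu\bigl(N(x)\triangle N(x')\bigr)\le2d,\qquad
\E\,\frac{\Phi(C,2\nu)}{|C|}\le\frac{\Phi(B,3\nu)}{|B|}.
\]
\end{lemma}

\begin{proof}
Each cell is chosen with probability proportional to its size, so $x'$ is uniform.

Let $g(L,z)$ be the probability, given $L$, that $z\in N(x)\triangle N(x')$. It vanishes for $z\in L$. Since $\nu(z)\Pr[z\notin L]=\Pr[z\in L]$, the first expectation equals $\E\sum_{z\in L}g(L-z,z)$. If $P$ is the distribution of the trace of $x$ on $L$, then
\[
\sum_{z\in L}g(L-z,z)=\sum_{z\in L}\ \sum_{F\subseteq L-z}\frac{2P(F)P(F+z)}{P(F)+P(F+z)}\le2d
\]
by Lemmas \ref{known}(b) and \ref{weighted}.

The second expectation equals $|B|^{-1}\,\E\sum_{C'}\Phi(C',2\nu)$, where $C'$ ranges over all cells. A set $S$ shattered by a cell is disjoint from $L$. By Lemma~\ref{known}(a), the number of cells that shatter $S$ is at most the number of sets $R\subseteq L\setminus S$ such that $B$ shatters $R\cup S$. Also $\Pr[R\subseteq L]\le\prod_{z\in R}\nu(z)$. Thus
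\[
\E\sum_{C'}\Phi(C',2\nu)\le
\sum_{\substack{R\cap S=\emptyset\\ B\text{ shatters }R\cup S}}\ \prod_{z\in R}\nu(z)\prod_{z\in S}2\nu(z)=\Phi(B,3\nu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{vc}]
Put $q=32d$, $\Lambda=3^{d}e^{q}$ and $t=\lfloor\log n/\log(4\Lambda)\rfloor$. Let $U_B$ denote the uniform probability measure on $B$.

We label the complete binary tree of depth $t$. The root $r$ gets $B_r=V$ and $\nu_r=qU_V$. For each child $v$ of a node $u$, independently, obtain $(x_v,B_v)$ by refining $B_u$ by $\nu_u$, and set
\[
\nu_v=2\nu_u+qU_{B_v}.
\]
Given the labels of $u$ and its ancestors, the two subtrees below $u$ are independent. Moreover, by Lemma~\ref{refine}, $x_v$ is then uniform on $B_u$ for every proper descendant $v$ of $u$.

\medskip\noindent\emph{Repeated vertices.}
By \eqref{growth} and Lemma~\ref{refine}, the expectation of $\Phi(B_v,\nu_v)/|B_v|$ grows by a factor of at most $\Lambda$ at each level. At the root it is at most $e^{q}/n$. So $\E(1/|B_u|)\le\Lambda^{t}/n$ for every node $u$ that is not a leaf. Two distinct leaves with last common ancestor $u$ receive the same vertex with probability $\E(1/|B_u|)$. The expected number of such pairs of leaves is therefore at most $(4\Lambda)^{t}/n\le1$.

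\medskip\noindent\emph{Conflicts.}
Let $v,v'$ be nodes of equal depth with distinct parents $u,u'$. They \emph{conflict} if exactly one of $x_vx_{v'}$ and $x_ux_{u'}$ is an edge of $G$. In that case
\[
x_{v'}\in N(x_v)\triangle N(x_u)\quad\text{or}\quad x_u\in N(x_{v'})\triangle N(x_{u'}).
\]
Let $u_0,\dots,u_i=u$ be the path from the root to $u$. If the last common ancestor of $v$ and $v'$ is $u_j$, then each of the two events has probability $\E\,U_{B_{u_j}}(N(x_v)\triangle N(x_u))$, by independence and symmetry. For each $j<i$ there are $2^{i-j}$ such nodes $v'$, and
\[
\sum_{j<i}2^{i-j}U_{B_{u_j}}=\frac2q\,\nu_{u_{i-1}}.
\]
Now $(x_u,B_u)$ was obtained by refining $B_{u_{i-1}}$ by $\nu_{u_{i-1}}$, and $x_v$ is a further uniform vertex of $B_u$. By Lemma~\ref{refine}, the number $c_v$ of nodes in conflict with $v$ satisfies $\E c_v\le(4/q)\cdot2d=1/4$.

\medskip\noindent\emph{Selecting leaves.}
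Order each level of the tree uniformly and independently at random, as in the Caro--Wei proof of Tur\'an's theorem. A leaf \emph{survives} if every node on its path from the root precedes all nodes in conflict with it. Given the labels, this has probability $\prod_v(1+c_v)^{-1}\ge2^{-\sum_vc_v}$, where $v$ ranges over the $t$ non-root nodes of the path. By Jensen's inequality, the expected number of surviving leaves is at least $2^{t}\cdot2^{-t/4}$. So in some outcome there are at least $2^{3t/4}-1$ surviving leaves with distinct vertices.

No two ancestors of surviving leaves conflict. Thus, if two surviving leaves descend from siblings $v$ and $v'$ respectively, their vertices are adjacent exactly when $x_vx_{v'}\in E(G)$. The selected vertices therefore induce a graph built from single vertices by disjoint unions and complete joins. By induction, in such a graph the product of the clique number and the independence number is at least the number of vertices.

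Note that $\log(4\Lambda)\le50d$, so $n^{1/(250d)}<2^{(t+1)/5}$. If $t\ge4$, we obtain a clique or an independent set of size at least $(2^{3t/4}-1)^{1/2}\ge2^{t/4}\ge2^{(t+1)/5}$. If $t<4$, then $n^{1/(250d)}<2$ and the bound is trivial.

\medskip\noindent\emph{Sharpness.}
We use the usual sparse random graph; compare \cite{fps,swz}. Fix $d>8$, the other cases being trivial, and choose edges independently with probability $n^{-8/d}$. A shattered set of size $d+1$ and its witnesses span at least $(d+1)2^{d-1}$ edges on at most $2^{d+2}$ vertices. The expected number of such subgraphs tends to $0$ as $n\to\infty$. With high probability, all cliques and independent sets have size $O(n^{8/d}\log n)$. So no exponent greater than $8/d$ is possible.
\end{proof}

\end{document}
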